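\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools,microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\I}{\mathsf I}
\newcommand{\dH}{\dim_{\mathrm H}}
\numberwithin{equation}{section}

\title[Projection bounds for $L^q$ dimensions]
{Sharp Projection Bounds\\ for $L^q$ Dimensions of Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest possible loss of $L^q$ dimension under orthogonal
projection of a planar measure, for every $1<q\le\infty$ and outside an
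exceptional set of any prescribed dimension. One measure attains the bound
for all $q$ at once. Up to a critical exponent the bound equals the sharp
bound of Ren and Wang for Hausdorff dimension, and beyond it the extremal
measures lie on short segments. We deduce sharp exceptional-set estimates
for correlation dimension and for $L^q$ densities. For measures of dimension
at most one we obtain sharp estimates in every dimension and codimension.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The $L^q$ dimensions of a measure record how much mass small cubes can
carry. Let $\mu$ be a compactly supported Borel probability measure on
$\R^n$, and let $\DD_r$ be the grid of half-open cubes of dyadic side $r$.
For $1<q\le\infty$ put $q'=q/(q-1)$, with $\infty'=1$, and
\[
 \|\mu\|_{q,r}=\bigl\|(\mu(Q))_{Q\in\DD_r}\bigr\|_{\ell^q},\qquad
 D_q\mu=\liminf_{r\to0}\frac{q'\log\|\mu\|_{q,r}}{\log r}.
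\]
Thus $D_2\mu$ is the correlation dimension, which is the supremum of the
exponents of finite energy, and $D_\infty\mu$ is the Frostman exponent.

Zang, Zhao, Zhao and Zhou~\cite{ZZZZ} recently found sharp projection bounds
for the intermediate dimensions of measures, which express uniform
\emph{lower} bounds on mass. We study \emph{upper} bounds on mass. How much
of $D_q\mu$ can a projection destroy, and for how many directions?

For $1<q\le2$, almost every projection has the expected dimension
\cite{HK,SY}. Hunt and Kaloshin~\cite{HK} showed that this fails for $q>2$.
The classical exceptional-set estimates of Kaufman~\cite{Kau},
Falconer~\cite{Fal} and Peres--Schlag~\cite{PS} are proved with energies, so
they bound $D_2$. For Hausdorff dimension they were improved by
Bourgain~\cite{Bou} and by Orponen and Shmerkin~\cite{OS1,OS2}, and Ren and
Wang~\cite{RW} proved the sharp planar bound conjectured by
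Oberlin~\cite{Ob1}. These improvements control the projections of subsets
whose measure is not polynomially small. An $L^q$ norm, however, can be
carried by a subset of polynomially small measure which changes with the
direction. To our knowledge the sharp exceptional-set bound was not known
even for $q=2$.

For $V\in G(n,m)$, let $\mu_V$ be the image of $\mu$ under the orthogonal
projection $P_V$. Write $(x)_+=\max\{x,0\}$ and $s_1=\min\{s,1\}$. For
$0<s\le2$ and $\sigma>0$, define
\begin{equation}\label{eq:AB}
 A(s,\sigma)=\min\Bigl\{s,\frac{s+\sigma}2,1\Bigr\},\qquad
 B_q(s,\sigma)=\begin{cases}
 \dfrac{q's\sigma}{s_1+\sigma},&\sigma\ge s-1,\\[8pt]
 s-1+(q'-1)\sigma,&\sigma\le s-1,
 \end{cases}
\end{equation}
and set $U_q(s,\sigma)=\min\{A(s,\sigma),B_q(s,\sigma)\}$.

\subsection{Projection bounds and exceptional directions}

Our main theorem answers both questions in the plane, with no assumption on
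the measure.

\begin{theorem}\label{thm:main}
Let $1<q\le\infty$, $0<s\le2$ and $0<\sigma\le1$. If $\mu$ is a measure on
$\R^2$ with $D_q\mu\ge s$, then
\[
 \HH^\sigma\{V\in G(2,1):D_q\mu_V<U_q(s,\sigma)\}=0.
\]
\end{theorem}

The threshold cannot be raised for any value of the three parameters.

\begin{theorem}\label{thm:sharp}
For every $0<s\le2$ and $0<\sigma\le1$ there are a measure $\mu$ on $\R^2$
and a set $\mathcal E\subset G(2,1)$ with $\HH^\sigma(\mathcal E)>0$ such that
\[
 D_q\mu=s,\qquad D_q\mu_V=U_q(s,\sigma),
 \qquad V\in\mathcal E,\ 1<q\le\infty.
\]
\end{theorem}

There is a single transition, at the value $\kappa$ of $q'$ for which
$B_q=A$:
\begin{equation}\label{eq:kappa}
 \kappa=\frac{A(s,\sigma)(s_1+\sigma)}{s\sigma}\quad(\sigma\ge s-1),\qquad
 \kappa=1+\frac{A(s,\sigma)-s+1}{\sigma}\quad(\sigma\le s-1).
\end{equation}
For $q'\ge\kappa$ the threshold is $A(s,\sigma)$, the Ren--Wang threshold
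for Hausdorff dimension. Their projection theorem therefore holds in $L^q$
on this range of exponents, and on no larger range. At $q=\infty$ the
threshold agrees with the incidence exponent of Fu and Ren~\cite{FR}.
Interpolation between these two ends does not give
Theorem~\ref{thm:main}, since a bound on Hausdorff dimension gives no lower
bound for $D_q$ at any $q>1$.

For $q=2$ and $0<u\le s=D_2\mu\le1$, the two theorems give the sharp estimate
\begin{equation}\label{eq:correlation}
 \dH\{V:D_2\mu_V<u\}\le\frac{us}{2s-u}.
\end{equation}
When $u<s$, this is smaller than Kaufman's bound $u$ and larger than
Oberlin's bound $2u-s$. Kaufman's theorem is thus not sharp even for
energies, while Oberlin's bound is false for them.

Taking $\sigma=1$ quantifies the failure found by Hunt and Kaloshin.

\begin{corollary}\label{cor:ae}
If $\mu$ is a measure on $\R^2$ and $s=D_q\mu$, then
\[
 D_q\mu_V\ge\min\Bigl\{s,\ 1,\ \frac{q's}{1+s_1}\Bigr\}
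\]
for almost every $V\in G(2,1)$. This is best possible for every $s$ and $q$.
\end{corollary}

\subsection{Densities}

When $s>1$, the theorem also decides for how many directions the projection
can fail to have an $L^q$ density.

\begin{corollary}\label{cor:density}
Let $1<s<2$ and $2\le q<\infty$. Suppose that $\mu$ is a measure on $\R^2$
with $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r$. Then
\begin{equation}\label{eq:density}
 \dH\{V:\mu_V\notin L^q\}\le
 \max\Bigl\{2-s,\ (q-1)\min\Bigl\{2-s,\frac1{1+q(s-1)}\Bigr\}\Bigr\}.
\end{equation}
Whenever the right-hand side is at most $1$, it cannot be lowered.
\end{corollary}

The Sobolev estimate of Peres and Schlag~\cite{PS} gives the bound
$3-s-2/q$; see \cite{DOV} for averaged $L^q$ estimates. For $1<s<3/2$,
Corollary~\ref{cor:density} shows that Falconer's $L^2$ bound $2-s$ remains
valid on an interval of exponents $q>2$.

\subsection{Higher dimensions}

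For measures of dimension at most one, the problem can be solved on every
Grassmannian.

\begin{theorem}\label{thm:higher}
Let $1\le m<n$, $1<q\le\infty$ and $0<u\le s\le1$. Put
\[
 b=\max\Bigl\{2u-s,\ \Bigl(\frac{q'}u-\frac1s\Bigr)^{-1}\Bigr\},
\]
and suppose that $b\le m$. If $\mu$ is a measure on $\R^n$ with
$D_q\mu=s$, then
\begin{equation}\label{eq:higher}
 \dH\{V\in G(n,m):D_q\mu_V<u\}\le m(n-m-1)+b.
\end{equation}
For every $\varepsilon>0$ there is such a measure for which the left-hand
side exceeds $m(n-m-1)+b-\varepsilon$.
\end{theorem}

At $q=\infty$ we have $b=(1/u-1/s)^{-1}$. The same exponent appears in
\cite{ZZZZ} for lower mass bounds when the quasi-Assouad dimension is
infinite. We do not settle the case $n\ge3$, $s>1$.

\subsection{Methods and organization}

A failure of the $L^q$ bound gives a random pair consisting of a point and a
slope, and hence a random line through the point. We bound the mutual
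information of the point and the line from below. The one deep input is the
Furstenberg set estimate of Ren and Wang. It requires non-concentration of
the points and of the slopes through each point, and here both conditions
fail by powers of the scale.

We therefore move through a two-parameter family of rectangles. One move
shrinks the rectangle. The other narrows the range of slopes, and it improves
the Frostman bound on all the thinner rectangles. A potential weighs the
remaining information against the two defects of non-concentration. We show
that one of the two moves always keeps this potential from increasing.

Several ingredients come from earlier work. Branching functions of
rectangles with slopes are used by Cohen, Pohoata and Zakharov~\cite{CPZ}.
Lemma~\ref{lem:chain}(iii) is an entropy form of the induction on scales in
\cite{OS1}, and Lemma~\ref{lem:subdivide} is a scale decomposition of the
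kind found in \cite{KS,OS1}. Our passage through the scales of the slope is
related to the two-ends estimates of Wang and Wu~\cite{WW}. The examples
combine the grids of Kaufman and Mattila~\cite{KM} with segments in many
directions, as in \cite{HK,FR}.

Section~\ref{sec:definitions} collects the tools.
Section~\ref{sec:entropy} proves the information estimate, and
Section~\ref{sec:quantitative} turns it into a projection bound at one
scale. Section~\ref{sec:exception} treats exceptional directions, and
Section~\ref{sec:sharp} constructs the extremal measures.

\section{Dimensions of measures}\label{sec:definitions}

Measures are compactly supported, logarithms have base two, and the
constants in $\lesssim$ do not depend on the scale. We use the following
standard facts. The first two follow from H\"older's inequality and the
monotonicity of $\ell^q$ norms. The other two hold because a set of
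diameter $O(r)$ meets boundedly many cubes of $\DD_r$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] If $E$ is covered by $k$ sets of diameter $O(r)$, then
$\|\mu\|_{q,r}\gtrsim\mu(E)k^{-1/q'}$.
\item[(ii)] If $1<q_0\le q\le\infty$, then
$(q'/q_0')D_{q_0}\mu\le D_q\mu\le D_{q_0}\mu$.
\item[(iii)] Lipschitz maps do not increase $D_q$.
\item[(iv)] If $q<\infty$, then
$\|\mu\|_{q,r}^q\sim\int\mu(B(x,r))^{q-1}\,d\mu(x)$.
\end{enumerate}
\end{lemma}

The function $V\mapsto D_q\mu_V$ is Borel, so Frostman's lemma applies to
its sublevel sets. In the plane we use the maps
$\pi_e(p)=p_2-ep_1$, $0\le e<1$. After finitely many rotations, and up to
bounded factors, they give all orthogonal projections.

Write $|X|_\Delta$ for the $\Delta$-covering number of $X$. A nonempty set
$X$ is a \emph{$(\Delta,t,C)$-set} if
$|X\cap B(x,r)|_\Delta\le Cr^t|X|_\Delta$ for all $x$ and $\Delta\le r\le1$.
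The following is \cite[Theorem~4.1]{RW}, with tubes described by slope and
intercept.

\begin{theorem}[Ren--Wang]\label{thm:RW}
Given $0<t\le2$, $0<\gamma\le1$ and $\varepsilon>0$, there is $\eta>0$ such
that the following holds for small $\Delta$. Let $X\subset[0,1]^2$ be a
$(\Delta,t,\Delta^{-\eta})$-set. For each $p\in X$, let
$\Theta_p\subset[0,1]$ be a $(\Delta,\gamma,\Delta^{-\eta})$-set with
$|\Theta_p|_\Delta\ge M$. Then
\[
 \bigl|\{(\theta,\pi_\theta p):p\in X,\ \theta\in\Theta_p\}\bigr|_\Delta
 \ge\Delta^{-A(t,\gamma)+\varepsilon}M.
\]
\end{theorem}

We extend $A$ by $A(0,\gamma)=0$ and $A(t,0)=(t-1)_+$. Then $A$ is
nondecreasing in both variables, $1$-Lipschitz in $t$, and concave in
$\gamma\in[0,1]$. A function $\phi$ is \emph{$t$-superlinear on $[w,w']$} if
$\phi(v)-\phi(w)\ge t(v-w)$ for all $v\in[w,w']$.

\section{The two-scale information estimate}\label{sec:entropy}

\subsection{Regular configurations}

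A \emph{configuration} is a sequence of scales $\delta=2^{-N}\to0$ together
with, for each scale, a probability measure $\Gamma$ on pairs $(p,e)$, where
$p=(p_1,p_2)$ and $p_1,p_2,e\in\delta\Z\cap[0,1)$. Let $[v]_x$ be the real
number $v$ rounded down to a multiple of $2^{-\lfloor Nx\rfloor}$. Let
$[v]_{x,y}$ be $v$ rounded down to a multiple of
$2^{-\lfloor Nx\rfloor-\lfloor Ny\rfloor}$. For $x,y\ge0$ with $x+y\le1$,
define the random variable
\[
 C(x,y)=\bigl([p_1]_x,\ [e]_y,\ [\,p_2-[e]_yp_1]_{x,y}\bigr).
\]
It specifies the slope to accuracy $\delta^y$, and a parallelogram with that
slope and sides about $\delta^x$ and $\delta^{x+y}$ which contains $p$.
Thus $C(0,0)$ is constant, $C(x,0)$ is a square, and $C(1,0)$ is the point
$p$. The variable $\ell=C(0,1)$ is the line through $p$ with slope $e$, at
resolution $\delta$.

We say that $Z'$ \emph{determines} $Z$ if each value of $Z'$ is compatible
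with $O(1)$ values of $Z$. Since
\[
 (p_2-[e]_yp_1)-(p_2-[e]_{y'}p_1)=([e]_{y'}-[e]_y)p_1,\qquad
 |[e]_{y'}-[e]_y|\lesssim\delta^{\min\{y,y'\}},
\]
we have the following rule:
\begin{equation}\label{eq:rule}
 \bigl(C(x',y'),[p_1]_x,[e]_y\bigr)\text{ determines }C(x,y)
 \quad\text{whenever }x+y\le x'+y'.
\end{equation}

By a \emph{tuple} we mean a finite list of variables of the forms $C(x,y)$,
$[p_1]_x$ and $[e]_y$. A configuration is \emph{regular} if for every tuple
$Z$ there is a number $h(Z)$ such that $Z$ takes at most
$\delta^{-h(Z)-o(1)}$ values, each with probability at most
$\delta^{h(Z)-o(1)}$.

\begin{lemma}\label{lem:regular}
Every configuration becomes regular after passing to a subsequence and
conditioning each measure on a set of measure $\delta^{o(1)}$.
\end{lemma}

\begin{proof}
Discard the pairs of probability less than $\delta^4$, whose total mass is
at most $\delta$. Given tuples $Z_1,\dots,Z_k$, sort the remaining pairs
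according to the dyadic sizes of the probabilities of their values
$Z_1,\dots,Z_k$. There are $O(N)^k$ classes, and we condition on the
heaviest. If the common size for $Z_i$ is $\delta^{h_i}$, then $Z_i$ now
takes $O(\delta^{-h_i})$ values, each with probability at most
$O(N)^k\delta^{h_i}$. Enumerate the tuples with rational parameters, let $k$
grow slowly, and pass to a diagonal subsequence on which all exponents
converge.

Changing the parameters of a tuple by at most $\eta$ gives a tuple which
determines it, and is determined by it, up to $\delta^{-O(\eta)}$
possibilities. Regularity therefore extends to real parameters, and $h$ is
Lipschitz in the parameters.
\end{proof}

Fix a regular configuration. The number $h(Z)$ is the limit of the Shannon
entropy of $Z$ divided by $N$. The corresponding conditional entropies
$h(Z\mid Z')$ and mutual informations $\I(Z;Z'\mid Z'')$ satisfy the usual
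chain rules and inequalities. Also $h(Z\mid Z')=0$ if $Z'$ determines $Z$.
Define the continuous functions
\begin{gather*}
 G(x,y)=h(C(x,y)),\qquad g(y)=h([e]_y\mid p),\qquad
 R(x,y)=\I(p;\ell\mid C(x,y)),\\
 F(x,y;L)=\I\bigl(C(x+L,y);C(x,y+L)\mid C(x,y)\bigr),\qquad x+y+L\le1.
\end{gather*}
The functions $G(\cdot,y)$ and $g$ are nondecreasing, with Lipschitz
constants $2$ and $1$, and $g(0)=0$. The function $R$ is the information
about the point and the line which remains inside a cell. The function $F$
is the part of it seen at relative scale $\delta^L$.

\begin{lemma}\label{lem:chain}
Whenever the terms are defined,
\begin{enumerate}
\item[(i)] $R(x,y)-R(x+L,y)\ge F(x,y;L)$;
\item[(ii)] $R(x,y)-R(x,y+L)=[G(x,y+L)-G(x,y)]-[g(y+L)-g(y)]\ge F(x,y;L)$;
\item[(iii)] $F(x,y;L+L')\ge F(x,y;L)+F(x+L,y;L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C=C(x,y)$, $P=C(x+L,y)$ and $T=C(x,y+L)$. By \eqref{eq:rule}, each
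of $P$ and $T$ determines $C$, the pair $(p,C)$ determines $P$, and
$(\ell,C)$ determines $T$. The chain rule gives
\[
 R(x,y)=\I(P;\ell\mid C)+R(x+L,y)=\I(p;T\mid C)+R(x,y+L).
\]
Both $\I(P;\ell\mid C)$ and $\I(p;T\mid C)$ are at least $\I(P;T\mid C)$.
The pairs $(p,C)$ and $(p,[e]_y)$ determine each other, and so do $(p,T)$
and $(p,[e]_{y+L})$. Hence $h(T\mid p,C)=g(y+L)-g(y)$. This proves (i)
and (ii).

For (iii), put $P'=C(x+L+L',y)$ and $T'=C(x,y+L+L')$. Then
\[
 \I(P';T'\mid C)=\I(P;T'\mid C)+\I(P';T'\mid P).
\]
By \eqref{eq:rule}, $T'$ determines $T$, and $(T',P)$ determines
$C(x+L,y+L')$. The two terms are therefore at least $F(x,y;L)$ and
$F(x+L,y;L')$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $0\le t\le2$, $0\le\gamma\le1$ and $L>0$. If $G(\cdot,y)$ is
$t$-superlinear on $[x,x+L]$ and $g$ is $\gamma$-superlinear on $[y,y+L]$,
then
\[
 F(x,y;L)\ge A(t,\gamma)L.
\]
\end{lemma}

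\begin{proof}
Keep the notation $C,P,T$. The pair $(T,[p_1]_{x+L})$ determines $P$, so
\[
 F(x,y;L)=h(P\mid C)-h(P\mid T)\ge tL-L.
\]
As $F\ge0$, this covers the cases $t=0$ and $\gamma=0$.

Suppose that $t,\gamma>0$. Since $(p,[e]_y)$ determines $P$,
\begin{equation}\label{eq:slopes}
 h([e]_{y+w}\mid P)\ge g(y+w)-g(y)\ge\gamma w,\qquad0\le w\le L.
\end{equation}
Fix a small $\eta>0$ and a finite grid in $[0,L]$ which has mesh at most
$\eta$ and contains $0$ and $L$. Consider the tuples $C(x+w,y)$ and
$(P,[e]_{y+w})$, for $w$ in the grid, together with $(C,T)$. Repeatedly
delete all pairs belonging to a value of one of these tuples $Z$ whose
remaining probability is less than $\delta^{h(Z)+\eta}$. Each value is
deleted at most once, so the total deleted mass is at most
$\delta^{\eta-o(1)}$. Every surviving value has remaining probability
$\delta^{h(Z)+O(\eta)}$. Consequently, if one of these tuples $Z'$ refines
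another $Z$, each surviving value of $Z$ splits into
$\delta^{-h(Z'\mid Z)+O(\eta)}$ surviving values of $Z'$.

Fix a surviving value of $C$. Map its parallelogram affinely onto the unit
square, so that its interval of slopes becomes $[0,1)$, and put
$\Delta=\delta^L$. The values of $C(x+w,y)$ become dyadic squares of side
about $\delta^w$. By the hypothesis on $G$, the surviving values of $P$ form
a $(\Delta,t,\delta^{-O(\eta)})$-set. By \eqref{eq:slopes}, the rescaled
slopes $[e]_{y+L}$ occurring with any one of them form a
$(\Delta,\gamma,\delta^{-O(\eta)})$-set. The size of this set is
$\delta^{-h(T\mid P)+O(\eta)}$, because $(P,T)$ and $(P,[e]_{y+L})$
determine each other. Each value of $T$ fixes the slope and the intercept
of the rescaled line to within $O(\Delta)$, and there are
$\delta^{-h(T\mid C)+O(\eta)}$ such values.

Apply Theorem~\ref{thm:RW}, and let $\eta$ and then $\varepsilon$ tend to
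zero. We obtain $h(T\mid C)\ge h(T\mid P)+A(t,\gamma)L$, as required.
\end{proof}

\subsection{Growth of the Frostman bound}

The next lemma removes a superlinearity hypothesis at a linear cost.

\begin{lemma}\label{lem:subdivide}
Let $\phi$ be continuous and nondecreasing on $[0,L]$, with $\phi(0)=0$.
Let $Q(w,w')$ satisfy $Q(w,w)=0$ and $Q(w,w'')\ge Q(w,w')+Q(w',w'')$ for
$w\le w'\le w''$. Fix $a\in\R$, $\lambda\ge0$ and $t_*>0$. Suppose that
$Q(w,w')\ge(a+\lambda t)(w'-w)$ whenever $0\le t\le t_*$ and $\phi$ is
$t$-superlinear on $[w,w']$. Then
\[
 Q(0,L)\ge aL+\lambda\min_{0\le w\le L}\{\phi(w)+t_*(L-w)\}.
\]
\end{lemma}

\begin{proof}
Fix $k\ge1$ and put $t_j=jt_*/k$. For $1\le j\le k$, let $w_j$ be the
largest minimizer of $\phi(w)-t_jw$. Set $w_0=0$ and $w_{k+1}=L$. The $w_j$
are nondecreasing, and $\phi$ is $t_j$-superlinear on $[w_j,w_{j+1}]$. For
$j<k$, minimality at $w_{j+1}$ gives
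$\phi(w_{j+1})-\phi(w_j)\le t_{j+1}(w_{j+1}-w_j)$. Hence
\[
 \sum_{j=0}^kt_j(w_{j+1}-w_j)\ge\phi(w_k)+t_*(L-w_k)-\frac{t_*L}k.
\]
Sum the hypothesis over these intervals and let $k\to\infty$.
\end{proof}

Fix $0<s\le2$ and define the continuous function
\[
 K(y)=\min_{0\le x\le1-y}\{G(x,y)-g(y)-sx\}.
\]
It measures the best $s$-dimensional Frostman bound valid for all cells of
eccentricity $\delta^y$. Note that $K(1)=G(0,1)-g(1)=R(0,0)$.

\begin{lemma}\label{lem:K}
If $0\le\gamma\le1$ and $g$ is $\gamma$-superlinear on $[y,y+L]$, then
\begin{equation}\label{eq:Kstep}
 K(y+L)-K(y)\ge A(s,\gamma)L.
\end{equation}
For all $0\le y\le1$ and $0<\gamma_*\le1$,
\begin{equation}\label{eq:Kgrowth}
 K(y)-K(0)\ge(s-1)_+y+\frac{A(s,\gamma_*)-(s-1)_+}{\gamma_*}
 \min_{0\le w\le y}\{g(w)+\gamma_*(y-w)\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\le1-y-L$. We apply Lemma~\ref{lem:subdivide} with
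$\phi(w)=G(x+w,y)-G(x,y)$, $Q(w,w')=F(x+w,y;w'-w)$ and $t_*=s$. Its
hypotheses follow from Lemmas~\ref{lem:chain}(iii) and~\ref{lem:local},
since $A(t,\gamma)\ge A(s,\gamma)-s+t$ for $t\le s$. Thus
\[
 F(x,y;L)\ge A(s,\gamma)L+\min_{0\le w\le L}\{G(x+w,y)-G(x,y)-sw\}.
\]
By Lemma~\ref{lem:chain}(ii),
\[
 G(x,y+L)-g(y+L)-sx\ge G(x,y)-g(y)-sx+F(x,y;L)\ge K(y)+A(s,\gamma)L.
\]
This proves \eqref{eq:Kstep}. For \eqref{eq:Kgrowth}, apply
Lemma~\ref{lem:subdivide} with $\phi=g$ and $Q(w,w')=K(w')-K(w)$, using
\eqref{eq:Kstep} and the concavity of $A(s,\cdot)$.
\end{proof}

\subsection{The main estimate}

The parameters $d$ and $c$ below are the defects of non-concentration of the
points and of the slopes through a point. The coefficient of $c$ fixes the
location of the transition in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:core}
Let $0<s\le2$, $0<\sigma\le1$ and $c,d\ge0$. Suppose that a regular
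configuration satisfies
\[
 G(x,0)\ge sx-d,\qquad G(0,y)\ge\sigma y,\qquad g(y)\ge\sigma y-c
\]
for all $x,y\in[0,1]$. Then, with $\kappa$ as in \eqref{eq:kappa},
\begin{equation}\label{eq:core}
 \I(p;\ell)+d\ge(s-1)_+,\qquad \I(p;\ell)+d+(\kappa-1)c\ge A(s,\sigma).
\end{equation}
\end{proposition}

\begin{proof}
Write $A=A(s,\sigma)$. We have $K(0)\ge-d$ and $K(1)=R(0,0)=\I(p;\ell)$. The
first inequality is \eqref{eq:Kstep} with $\gamma=0$. If $\sigma\ge s$ or
$\sigma\le s-1$, then $\kappa-1=(A-(s-1)_+)/\sigma$, and the second
inequality is \eqref{eq:Kgrowth} with $y=1$ and $\gamma_*=\sigma$. We may
therefore assume that $s-1<\sigma<s$.

\emph{Parameters.}
Put
\[
 \alpha=\frac As,\qquad\beta=\kappa-1,\qquad
 \sigma_0=2A-s=\min\{\sigma,2-s\},\qquad
 \gamma_*=\frac{\sigma\sigma_0}{\sigma_0+A}.
\]
Since $A\ge\sigma$, we have $0<\gamma_*<\sigma_0$ and $\beta\ge0$. Also
$0<\alpha\le1$ and $\kappa-\alpha=\alpha s_1/\sigma$. For
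$0<\gamma\le\sigma_0$ we have $A(s,\gamma)=(s+\gamma)/2$, and in particular
$A(s,\sigma_0)=A$. Consider the affine function
\[
 Y(\gamma)=(1-\alpha)\frac{A\gamma}{\sigma_0}+\alpha\,\frac{s+\gamma}2
           +\beta(\sigma-\gamma)-A.
\]
We claim that
\begin{equation}\label{eq:Y}
 Y(\gamma)\ge0,\qquad\gamma_*\le\gamma\le\sigma_0.
\end{equation}
At one end, $Y(\sigma_0)=\beta(\sigma-\sigma_0)\ge0$. At the other,
$A\gamma_*/\sigma_0=\sigma-\gamma_*$, and so
\begin{equation}\label{eq:Ystar}
 Y(\gamma_*)
 =\alpha\Bigl[s_1\Bigl(1-\frac{\gamma_*}\sigma\Bigr)-\frac{s-\gamma_*}2\Bigr]
 =\alpha\,\frac{(2s_1-s)A-(s-\sigma)\sigma_0}{2(\sigma_0+A)}.
\end{equation}
If $s\le1$, the numerator is nonnegative because $A\ge\sigma_0$. If $s>1$,
it is nonnegative because $s-\sigma<1$ and $(2-s)A-\sigma_0=s(1-A)\ge0$.
This proves \eqref{eq:Y}.

\emph{The potential.}
On the triangle $x,y\ge0$, $x+y\le1$, define
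\[
 \Psi(x,y)=R(x,y)+\alpha\bigl[G(x,y)-g(y)-sx-K(y)\bigr]
           +\beta\bigl[c+g(y)-\sigma y\bigr]-A(1-x-y).
\]
Both brackets are nonnegative, so
\begin{equation}\label{eq:terminal}
 \Psi(x,y)\ge R(x,y)-A(1-x-y).
\end{equation}
Moreover, $\Psi(0,0)\le\I(p;\ell)+d+\beta c-A$. It suffices to prove that
$\Psi(0,0)\ge0$. Since $\alpha s=A$, Lemma~\ref{lem:chain} gives
\begin{align}
 \Psi(x,y)-\Psi(x+L,y)&\ge F(x,y;L)-\alpha[G(x+L,y)-G(x,y)],
 \label{eq:xmove}\\
 \Psi(x,y)-\Psi(x,y+L)&=(1-\alpha)[R(x,y)-R(x,y+L)]+\alpha[K(y+L)-K(y)]
 \notag\\
 &\qquad+\beta[\sigma L-g(y+L)+g(y)]-AL.\label{eq:ymove}
\end{align}

\emph{The first move.}
Let $y_0$ minimize $g(y)-\gamma_*y$ on $[0,1]$. Then $g$ is
$\gamma_*$-superlinear on $[y_0,1]$, and the minimum in \eqref{eq:Kgrowth}
at $y=y_0$ equals $g(y_0)$. Also
\[
 R(0,0)-R(0,y_0)=G(0,y_0)-g(y_0)\ge\sigma y_0-g(y_0).
\]
Insert these facts into \eqref{eq:ymove}. Using $s_1+(s-1)_+=s$ and then
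\eqref{eq:Ystar}, we obtain
\begin{align*}
 \Psi(0,0)-\Psi(0,y_0)
 &\ge\frac{\alpha s_1}\sigma\bigl(\sigma y_0-g(y_0)\bigr)
       +\alpha[K(y_0)-K(0)]-\alpha sy_0\\
 &\ge\alpha g(y_0)\Bigl[\frac{(s+\gamma_*)/2-(s-1)_+}{\gamma_*}
       -\frac{s_1}\sigma\Bigr]
 =\frac{g(y_0)}{\gamma_*}\,Y(\gamma_*)\ge0.
\end{align*}

\emph{The later moves.}
Fix $\varepsilon>0$. Let $\Omega$ be the set of points $(x,y)$ of the
triangle such that $g$ is $\gamma_*$-superlinear on $[y,1-x]$ and
\[
 \Psi(x,y)\le\Psi(0,0)+\varepsilon(x+y).
\]
This set is compact and contains $(0,y_0)$. Choose $(x,y)\in\Omega$ with
$x+y$ maximal, and put $r=1-x-y$. We show that $\Psi(x,y)\ge0$. This gives
$\Psi(0,0)\ge-\varepsilon$ and completes the proof.

If $r=0$, use \eqref{eq:terminal}. Otherwise set
\[
 t=\inf_{0<w\le r}\frac{G(x+w,y)-G(x,y)}w,\qquad
 \gamma=\inf_{0<w\le r}\frac{g(y+w)-g(y)}w\ge\gamma_*.
\]
By Lemma~\ref{lem:local}, $F(x,y;L)\ge A(t,\gamma)L$ for every $0<L\le r$.
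If $t\ge s$ and $\gamma\ge\sigma_0$, then $R(x,y)\ge F(x,y;r)\ge Ar$, and
\eqref{eq:terminal} applies again. The two remaining cases contradict
maximality.

Suppose that $t<s$ and $t/s\le\gamma/\sigma_0$. Then
$A(t,\gamma)\ge\alpha t$. Choose $0<L\le r$ with
$G(x+L,y)-G(x,y)\le(t+\varepsilon)L$. By \eqref{eq:xmove},
$\Psi(x+L,y)\le\Psi(x,y)+\varepsilon L$. Hence $(x+L,y)\in\Omega$.

Suppose finally that $\gamma<\sigma_0$ and $\gamma/\sigma_0<t/s$. Then
$A(t,\gamma)\ge A\gamma/\sigma_0$. Let $L$ minimize
\[
 g(y+w)-g(y)-(\gamma+\varepsilon/\kappa)w,\qquad0\le w\le r.
\]
The minimum is negative, so $L>0$ and
$g(y+L)-g(y)\le(\gamma+\varepsilon/\kappa)L$. By minimality, $g$ is
$\gamma_*$-superlinear on $[y+L,1-x]$. Lemma~\ref{lem:chain}(ii),
\eqref{eq:Kstep}, \eqref{eq:ymove} and \eqref{eq:Y} now give
\[
 \Psi(x,y)-\Psi(x,y+L)\ge\bigl(Y(\gamma)-\varepsilon\bigr)L\ge-\varepsilon L.
\]
Hence $(x,y+L)\in\Omega$.
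\end{proof}

\section{Quantitative projection bounds}\label{sec:quantitative}

We now convert Proposition~\ref{prop:core} into an estimate at one scale,
uniform in the measure.

\begin{theorem}\label{thm:discrete}
Fix $1<q\le\infty$, $0<s\le2$, $0<\sigma\le1$ and $\varepsilon>0$. There is
$\eta>0$ such that the following holds for all small dyadic $\delta$. Let
$\mu$ and $\nu$ be probability measures on $[0,1)^2$ and $[0,1)$ with
\[
 \|\mu\|_{q,r}\le\delta^{-\eta}r^{s/q'},\qquad
 \|\nu\|_{\infty,r}\le\delta^{-\eta}r^\sigma,\qquad\delta\le r\le1.
\]
Then
\[
 \nu\bigl\{e:\|(\pi_e)_\#\mu\|_{q,\delta}>
 \delta^{(U_q(s,\sigma)-\varepsilon)/q'}\bigr\}\le\delta^\eta.
\]
\end{theorem}

\begin{proof}
Write $U=U_q(s,\sigma)$ and $A=A(s,\sigma)$. Suppose that the assertion
fails along a sequence with $\delta=2^{-N}\to0$ and $\eta\to0$. We pass to
subsequences without comment.

\emph{Construction of a configuration.}
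Condition $\nu$ on the set of bad slopes. Move the mass of each
$\delta$-square and of each $\delta$-interval to its least corner. This
changes the norms of the projections by bounded factors. The hypotheses
still hold with $\delta^{-o(1)}$ in place of $\delta^{-\eta}$, and every
slope in the support of $\nu$ satisfies
$\|(\pi_e)_\#\mu\|_{q,\delta}\ge\delta^{(U-\varepsilon)/q'+o(1)}$.

Intervals of projected mass less than $\delta^3$ make a negligible
contribution to this norm. Pigeonhole the mass and the number of the other
intervals, first for each $e$ and then over $e$. After conditioning $\nu$ on
a set of measure $\delta^{o(1)}$, we obtain $a,w\ge0$ and sets $X_e$ with
the following properties. Each $X_e$ is the preimage under $\pi_e$ of
$\delta^{-a+o(1)}$ intervals of $\DD_\delta$, and
\begin{equation}\label{eq:aw}
 \mu(X_e)=\delta^{w+o(1)},\qquad a+q'w\le U-\varepsilon.
\end{equation}
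Here we used that these intervals contribute $\delta^{w+a/q'+o(1)}$ to the
norm.

Pigeonholing once more, we find $c\ge0$ and a set $X$ such that
$\nu\{e:p\in X_e\}=\delta^{c+o(1)}$ for $p\in X$, and such that
$\{(p,e):p\in X\cap X_e\}$ has $\mu\times\nu$-measure $\delta^{w+o(1)}$.
Necessarily $c\le w$. Let $\Gamma_0$ be $\mu\times\nu$ conditioned on this
set, and let $\lambda$ be its first marginal. Let $\Gamma$ be the regular
configuration obtained from $\Gamma_0$ by Lemma~\ref{lem:regular}. Since
$\Gamma\le\delta^{-o(1)}\Gamma_0$, the measure $\Gamma$ and its marginals
satisfy
\begin{equation}\label{eq:domination}
 \Gamma\le\delta^{-c-o(1)}\lambda\times\nu,\qquad
 \Gamma_p\le\delta^{c-w-o(1)}\mu,\qquad
 \Gamma_e\le\delta^{-o(1)}\nu.
\end{equation}

\emph{Verification of the hypotheses.}
Mutual information is at most the relative entropy with respect to any
product probability measure. The first bound in \eqref{eq:domination}
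therefore gives $\I(p;e)\le c$. The third gives $h([e]_y)\ge\sigma y$. Hence
\[
 G(0,y)\ge\sigma y,\qquad g(y)=h([e]_y)-\I(p;[e]_y)\ge\sigma y-c.
\]
The measure $\Gamma_p$ is carried by $\delta^{-G(x,0)-o(1)}$ squares of side
about $\delta^x$. The second bound and Lemma~\ref{lem:basic}(i) give
\[
 \delta^{G(x,0)/q'+o(1)}\le\delta^{c-w+sx/q'-o(1)}.
\]
Thus $G(x,0)\ge sx-d$, where $d=q'(w-c)$. Finally,
\[
 \I(p;\ell)=\I(p;e)+h(\ell\mid e)\le c+a.
\]

\emph{Conclusion.}
Proposition~\ref{prop:core} yields
\begin{equation}\label{eq:two}
 a+d+c\ge(s-1)_+,\qquad a+d+\kappa c\ge A,
\end{equation}
while \eqref{eq:aw} says that $a+d+q'c\le U-\varepsilon$. If $q'\ge\kappa$,
then $a+d+q'c\ge A$. If $q'<\kappa$ and $\sigma\ge s-1$, then
\[
 a+d+q'c\ge\frac{q'}\kappa(a+d+\kappa c)\ge\frac{q'A}\kappa=B_q(s,\sigma).
\]
If $q'<\kappa$ and $\sigma<s-1$, a convex combination of the inequalities
\eqref{eq:two} gives
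\[
 a+d+q'c\ge s-1+\frac{q'-1}{\kappa-1}(A-s+1)=B_q(s,\sigma).
\]
Each case is a contradiction.
\end{proof}

\section{Exceptional directions}\label{sec:exception}

\subsection{The plane}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\mu$ is supported in $[0,1)^2$ and consider only slopes
in $[0,1)$. If the exceptional set has positive $\HH^\sigma$-measure,
Frostman's lemma gives a probability measure $\nu$ on it with
$\|\nu\|_{\infty,r}\lesssim r^\sigma$. Fix $\varepsilon>0$. Since
$D_q\mu\ge s$, the hypotheses of Theorem~\ref{thm:discrete} hold for all
small dyadic $\delta$. By the Borel--Cantelli lemma,
$D_q((\pi_e)_\#\mu)\ge U_q(s,\sigma)-\varepsilon$ for $\nu$-almost every $e$.
Letting $\varepsilon\to0$ gives a contradiction.
\end{proof}

The bounds in \eqref{eq:correlation} and Corollary~\ref{cor:ae} are the
cases $\sigma=us/(2s-u)$ and $\sigma=1$. Their sharpness follows from
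Theorem~\ref{thm:sharp}.

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The right-hand side of \eqref{eq:density} is the value of $\sigma$ at which
the increasing function $\min\{(s+\sigma)/2,B_q(s,\sigma)\}$ reaches $1$.
Let $\sigma\le1$ be larger than this value, and choose $q<q_1<\infty$ with
$B_{q_1}(s,\sigma)>1$. By Theorem~\ref{thm:main}, $D_{q_1}\mu_V=1$ for
$\HH^\sigma$-almost every $V$. Since $\sigma>2-s$, the Sobolev estimate
\cite[Proposition~6.1]{PS} shows that, for $\HH^\sigma$-almost every $V$,
the measure $\mu_V$ belongs to the Sobolev space $H^\eta$ for some $0<\eta<1$.

Fix $V$ with both properties. Let $\varphi_j$ be a smooth compactly
supported approximate identity at scale $2^{-j}$, and put
$f_j=\mu_V*(\varphi_{j+1}-\varphi_j)$. Then
\[
 \|f_j\|_{L^{q_1}}\lesssim2^{j/q_1'}\|\mu_V\|_{q_1,2^{-j}}\le2^{o(j)},
 \qquad\|f_j\|_{L^2}\lesssim2^{-\eta j}.
\]
By interpolation, $\sum_j\|f_j\|_{L^q}<\infty$, so $\mu_V\in L^q$.

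If $\sigma\le1$ is smaller than the right-hand side of \eqref{eq:density},
then $U_q(s,\sigma)<1$. A measure with an $L^q$ density on a line has
$D_q=1$. Proposition~\ref{prop:examples} below therefore proves sharpness.
\end{proof}

\subsection{Higher dimensions}

We use three known results. Here $0<\sigma\le m$, and all sets are Borel.
\begin{enumerate}
\item[(a)] If a measure $\nu$ on $G(n,m)$ satisfies
$\nu(B(V,r))\lesssim r^{m(n-m-1)+\sigma}$, then
$\nu\{V:|P_Vz|\le\rho|z|\}\lesssim\rho^\sigma$ for $z\ne0$
\cite[(5.12)]{Mat15}.
\item[(b)] If $E\subset G(n,1)$ has dimension greater than $n-2+\sigma$,
then there is a set of planes $\Pi\in G(n,2)$ of positive measure for which
the lines of $E$ contained in $\Pi$ form a set of dimension greater than
$\sigma$. This is the slicing theorem \cite[Theorem~10.10]{Mat95} in an
affine chart.
\item[(c)] If $E\subset G(n,m)$ has dimension at least $m(n-m-1)+\tau$,
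where $0<\tau\le1$, then the lines contained in members of $E$ form a subset
of $G(n,1)$ of dimension at least $n-2+\tau$. This is the theorem on unions
of affine planes in \cite{Ob2,Gan}, again in an affine chart.
\end{enumerate}

\begin{lemma}\label{lem:kaufman}
Let $0<s\le\sigma\le m$ and $1<q\le1+\sigma/s$. If $D_q\mu\ge s$, then
$D_q\mu_V\ge s$ for $\HH^{m(n-m-1)+\sigma}$-almost every $V\in G(n,m)$.
\end{lemma}

\begin{proof}
We may assume that the support of $\mu$ has diameter at most $1$. By
Frostman's lemma, it suffices to prove the assertion for $\nu$-almost every
$V$, where $\nu$ is a probability measure as in (a). For dyadic
$\delta<r\le1$, put
\[
 X_r(x,V)=\mu\{y:r/2<|x-y|\le r,\ |P_V(x-y)|\le\delta\},
\]
and let $X_\delta(x,V)=\mu(B(x,\delta))$. Then $X_r\le\mu(B(x,r))$, and (a)
gives $\int X_r\,d\nu\lesssim(\delta/r)^\sigma\mu(B(x,r))$. Use Jensen's
inequality when $q\le2$ and the pointwise bound when $q>2$. Since
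$\sigma\min\{1,q-1\}\ge s(q-1)$, we obtain
\[
 \int X_r^{q-1}\,d\nu\lesssim(\delta/r)^{s(q-1)}\mu(B(x,r))^{q-1}.
\]
Now $\mu_V(B(P_Vx,\delta))=\sum_rX_r(x,V)$, with $O(\log(1/\delta))$ terms.
Lemma~\ref{lem:basic}(iv) gives
$\int\|\mu_V\|_{q,\delta}^q\,d\nu\le\delta^{s(q-1)-o(1)}$, and the
Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:higher}]
Put $\sigma=b$, $A=A(s,\sigma)$ and $\kappa=A(s+\sigma)/(s\sigma)>1$. The
definition of $b$ gives $u\le\min\{A,q'A/\kappa\}$. If $q'<\kappa$, we use
Lemma~\ref{lem:basic}(ii) to replace $q$ by the exponent $q_0$ with
$q_0'=\kappa$. It is therefore enough to assume that $q'\ge\kappa$ and
$D_q\mu\ge s$, and to bound the dimension of
\[
 E_m=\{V\in G(n,m):D_q\mu_V<A\}.
\]

If $\sigma\ge s$, then $A=s$ and $q\le1+\sigma/s$, so
Lemma~\ref{lem:kaufman} applies.

Suppose that $\sigma<s$. Then $\kappa=(s+\sigma)^2/(2s\sigma)\ge2$, so
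$q\le2$. The case $n=2$ is Theorem~\ref{thm:main}. For $n\ge3$,
Lemma~\ref{lem:kaufman} with $m=\sigma=2$ shows that $D_q\mu_\Pi\ge s$ for
almost every $\Pi\in G(n,2)$. Apply Theorem~\ref{thm:main} to $\mu_\Pi$. The
lines of $E_1$ contained in $\Pi$ form a set of dimension at most $\sigma$,
and (b) gives $\dH E_1\le n-2+\sigma$. By Lemma~\ref{lem:basic}(iii), every
line contained in a member of $E_m$ belongs to $E_1$. Since $\sigma<1$,
(c) gives $\dH E_m\le m(n-m-1)+\sigma$.
\end{proof}

\section{Sharp exceptional-set exponents}\label{sec:sharp}

For $e\in\R^m$, define $\pi_e:\R\times\R^m\to\R^m$ by
$\pi_e(x_0,x')=x'-x_0e$. For $0<\sigma\le m$, let $W_\sigma$ be the set of
$e\in[0,1]^m$ for which the inequality
\[
 |e-\mathbf a/j|_\infty\le j^{-(m+1)/\sigma}
\]
has a solution $\mathbf a\in\{0,\dots,j\}^m$ for infinitely many integers
$j\ge1$. The theorems of Jarn\'{\i}k~\cite{Jar} for $\sigma<m$ and Dirichlet
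for $\sigma=m$ give $\HH^\sigma(W_\sigma)>0$. This one set of directions
serves both extremal constructions.

\begin{proposition}\label{prop:examples}
Let $m\ge1$, $0<s\le2$ and $0<\sigma\le m$. There is a measure $\mu$ on
$\R^{m+1}$ with $\mu(B(x,r))\lesssim r^s$ such that, for all $1<q\le\infty$
and $e\in W_\sigma$,
\[
 D_q\mu=s,\qquad D_q((\pi_e)_\#\mu)\le B_q(s,\sigma).
\]
If $m=1$, then also $D_q((\pi_e)_\#\mu)\le(s+\sigma)/2$.
\end{proposition}

\begin{proof}
For $k\ge1$, let $\mathcal F_k$ be the set of vectors $\mathbf a/j$ with
$2^{k-1}<j\le2^k$ and $\mathbf a\in\{0,\dots,j\}^m$. Put $M=2^{k(m+1)}$, so
that $\#\mathcal F_k\lesssim M$. Every $e\in W_\sigma$ is within
$O(M^{-1/\sigma})$ of $\mathcal F_k$ for infinitely many $k$. We call these
$k$ \emph{good} for $e$.

\emph{Segments.}
Define
\[
 \begin{array}{llll}
 \delta=M^{-(s_1+\sigma)/(s\sigma)},&\rho=\delta M^{1/\sigma},&n_0=1,
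   &\text{if }\sigma\ge s-1,\\[3pt]
 \delta=M^{-1/\sigma},&\rho=1,&n_0=\lceil\delta^{-(s-1-\sigma)}\rceil,
   &\text{if }\sigma<s-1.
 \end{array}
\]
In both cases $\delta\le\rho\le1$ and $\delta/\rho=M^{-1/\sigma}$. For each
$f\in\mathcal F_k$, take $n_0$ segments of length $\rho$ which start at the
origin and are parallel to $(1,f)$. Spread mass $1/(n_0M)$ uniformly on
each. If $s\le1$, this mass is $\rho^s$. If $s>1$, the mass per unit length
is at most $\delta^{s-1}$. In either case one segment gives mass $O(r^s)$ to
a cube of side $r\ge\delta$.

Translate the segments by independent uniform random vectors in
$[0,1]^{m+1}$. For a fixed cube of side $\delta\le r\le1$, their
contributions are independent and bounded by $O(r^s)$. The sum of their
means is $O(r^{m+1})=O(r^s)$. By Chernoff's inequality, the probability that
the cube receives mass greater than $\lambda r^s$ is $O(2^{-c\lambda})$ for
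a constant $c>0$. Only $2^{O(k)}$ dyadic cubes need to be considered. We can
therefore choose the translations so that each has mass $O(kr^s)$.

Convolve the resulting measure with normalized Lebesgue measure on
$[0,\delta]^{m+1}$, and call the result $\mu_k$. Then
$\mu_k(B(x,r))\lesssim kr^s$ for all $r>0$.

Let $k$ be good for $e$, with $|e-f|\lesssim\delta/\rho$. The $n_0$
thickened segments parallel to $(1,f)$ have total mass $1/M$, and each
projects into a set of diameter $O(\delta)$. By Lemma~\ref{lem:basic}(i), at
a dyadic scale $r\sim\delta$,
\begin{equation}\label{eq:segments}
 \|(\pi_e)_\#\mu_k\|_{q,r}\gtrsim M^{-1}n_0^{-1/q'}
 \sim\delta^{B_q(s,\sigma)/q'}.
\end{equation}

\emph{Grids.}
Put $\Delta=2^{-2k/\sigma}$ and $n_1=\lceil\Delta^{-s/2}\rceil$. In the
first coordinate plane, let $\lambda_k$ give mass $n_1^{-2}$ uniformly to
each of the squares
\[
 (i_1/n_1,i_2/n_1)+[0,\Delta]^2,\qquad0\le i_1,i_2<n_1.
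\]
The mass of a ball of radius $r$ is $O(\Delta^s(r/\Delta)^2)$ for
$r\le\Delta$, is $O(\Delta^s)$ for $\Delta\le r\le1/n_1$, and is $O(r^2)$
for $r\ge1/n_1$. Hence $\lambda_k(B(x,r))\lesssim r^s$. At a dyadic scale
$r\sim\Delta$, Lemma~\ref{lem:basic}(i) gives
\begin{equation}\label{eq:gridsource}
 \|\lambda_k\|_{q,r}\gtrsim\Delta^{s/q'}.
\end{equation}
Suppose that $m=1$ and that $k$ is good for $e$, with
$|e-a/j|\lesssim\Delta$. The values $(ji_2-ai_1)/(jn_1)$ of $\pi_{a/j}$ on
the grid number $O(2^kn_1)=O(\Delta^{-(s+\sigma)/2})$. Therefore
\begin{equation}\label{eq:grids}
 \|(\pi_e)_\#\lambda_k\|_{q,r}\gtrsim\Delta^{(s+\sigma)/(2q')}.
\end{equation}

\emph{The measure.}
Let $\mu$ be the normalization of $\sum_kk^{-3}(\mu_k+\lambda_k)$. It has
bounded support and satisfies $\mu(B(x,r))\lesssim r^s$, so $D_q\mu\ge s$.
The weights $k^{-3}$ are only logarithmically small in $\delta$ and
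$\Delta$. Thus \eqref{eq:gridsource} gives $D_q\mu=s$, and
\eqref{eq:segments} and \eqref{eq:grids}, along the good values of $k$, give
the bounds for the projections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $m=1$ in Proposition~\ref{prop:examples}. Every projection has $D_q$ at
most $\min\{s,1\}$, so $D_q((\pi_e)_\#\mu)\le U_q(s,\sigma)$ on $W_\sigma$.
By Theorem~\ref{thm:main}, equality holds for every rational $q$ outside an
$\HH^\sigma$-null set. Both sides are continuous in $q'\in[1,\infty)$, by
Lemma~\ref{lem:basic}(ii) and \eqref{eq:AB}. Equality therefore holds for
all $q$.
\end{proof}

\begin{proof}[Proof of sharpness in Theorem~\ref{thm:higher}]
Choose $\max\{0,b-\varepsilon\}<\sigma<b$ and put
$m_0=\lceil\sigma\rceil\le m$. By the definition of $b$, either
$B_q(s,\sigma)<u$, or else $(s+\sigma)/2<u$ and $m_0=1$.
Proposition~\ref{prop:examples} gives a measure $\mu$ on $\R^{m_0+1}$ with
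$D_q\mu=s$ and $D_q((\pi_e)_\#\mu)<u$ for all $e\in W_\sigma$.

Write $\R^n=\R^{n-m}\times\R^m$. Embed $\R\times\R^{m_0}$ using the first
coordinate of $\R^{n-m}$ and the first $m_0$ coordinates of $\R^m$. Use the
chart of $G(n,m)$ in which $V^\perp$ is the graph of an $m\times(n-m)$
matrix. If the first column of this matrix is $(e,0)$, then the restriction
of $P_V$ to $\R^{m_0+1}$ factors linearly through $\pi_e$. Hence
$D_q\mu_V<u$ whenever $e\in W_\sigma$. The other $m(n-m-1)$ entries are
free, so these subspaces form a set of dimension at least
$m(n-m-1)+\sigma$.
\end{proof}

\medskip
\noindent\textit{Further questions.}
The main case left open is $n\ge3$, $s>1$. For $m=n-1$ and $q=\infty$,
Proposition~\ref{prop:examples} suggests the almost-everywhere bound
$D_\infty\mu_V\ge ms/(m+1)$, which would follow from the Kakeya maximal
conjecture. It also remains to find the sharp bound for radial projections.
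There the grid construction applies directly only to centres on a line, so
the answer may differ from Theorem~\ref{thm:main}.

\end{document}
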